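# On the existence of complex structures along codimension-one foliations without invariant measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a smooth codimension-one foliation of a closed manifold with no transverse invariant measure. We prove that every almost complex structure along its leaves is homotopic to a smooth integrable one. The foliation stays fixed and the dimension is arbitrary. It follows that every smooth codimension-one foliation of $\mathbb S^5$ without compact leaf is a foliation by complex surfaces, in contrast with the Lawson foliation.

## 0. Introduction

Let $\mathcal F$ be a smooth codimension-one foliation of a closed manifold $M$. An almost CR-structure on $\mathcal F$ is an almost complex structure on $T\mathcal F$. When it is integrable, $\mathcal F$ is a foliation by complex manifolds.

Meersseman and Verjovsky [M-V2] proposed to fix $\mathcal F$ and to study all its integrable structures. They found strong rigidity. The Lawson foliation of $\mathbb S^5$ has almost CR-structures but no integrable one. On the foliation of [M-V1], an integrable structure is determined by the two compact leaves. (That foliation was later found to live on a manifold which is not simply connected [M-V3].) Both arguments start by applying the Enriques–Kodaira classification to a compact leaf. We show that the opposite behaviour holds for most foliations without compact leaves.

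1. If $\mathcal F$ has no transverse invariant measure, every almost CR-structure on $\mathcal F$ is homotopic, on the same foliation, to a smooth integrable one (Theorem A).
2. If $M$ is simply connected, it is enough that $\mathcal F$ have no compact leaf. On $\mathbb S^5$, *every* foliation without compact leaf is a foliation by complex surfaces (Theorem B).
3. Together with a theorem of Meigniez, this gives foliations by complex manifolds, with all leaves dense, on the odd spheres of dimension at least five.

On a single open manifold, every almost complex structure is homotopic to an integrable one. This was proved by Qian and Tang [Q-T], after low-dimensional results of Gromov, Landweber, Adachi and Samuelsen. It does not pass directly to foliations: the foliated h-principle of Bertelson [Be] needs an openness condition which closed manifolds do not satisfy. On a fixed foliation, h-principles are known for leafwise contact structures [C-P-P], [B-E-M] and, on manifolds with boundary, for leafwise conformal symplectic structures [B-M]. We know of no earlier general existence theorem for complex structures on a fixed foliation of a closed manifold, beyond the case of Riemann surfaces.

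Here is the idea of the proof. We first make the structure integrable outside finitely many defects, taken from a universal finite list. This follows the pattern of [B-E-M], and the defects are variants of the wrinkles of [E-M]. They cannot be removed in general, since this step also applies to the Lawson foliation. The main point is that any defects can be *exchanged* for a fixed number of new ones, of fixed type and in fixed position. In the absence of an invariant measure, the holonomy maps an interval into itself in arbitrarily many disjoint ways. This lets us feed the new defects back into the same exchange, as in the Ponzi schemes of [B-W], so that none remains. Each exchange leaves a small holomorphic error. We make these errors decay doubly exponentially, and this gives a $C^\infty$ result.

**Remark.** Some hypothesis on $\mathcal F$ is necessary for leaves of complex dimension two, by the Lawson example. In higher dimension, Theorem A with no hypothesis would apply to the product foliation of $X\times\mathbb S^1$. It would then solve Yau's problem on closed almost complex manifolds, which we do not solve.

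## 1. Preliminaries

Everything is $C^\infty$, and $n\geq2$. We use the following conventions.

(i) A *foliated manifold* is a manifold $X$ with a codimension-one foliation $\mathcal F$ whose leaves have dimension $2n$. A product with an interval is foliated by its slices, and $t$ denotes the last coordinate. Embeddings respect the foliations, and isotopies preserve each leaf.

(ii) A *structure* is an almost complex structure $J$ on $T\mathcal F$. The standard structure of $\mathbb C^n$ is denoted by $i$.

(iii) A *chart* of $J$ is a smooth map from an open set of $X$ to $\mathbb C^n$ which is a $J$-holomorphic local diffeomorphism on each leaf. Where $J$ has charts, it is integrable.

(iv) We write $z=(z_1,z')\in\mathbb C\times\mathbb C^{n-1}$ and $y=\operatorname{Re}z_1$. The *axis* is the real $z_1$-axis. Its points are denoted by real numbers.

### 1.1. Lifts

A holomorphic Haefliger structure on $X$ consists of local smooth maps $f_j$ to $\mathbb C^n$, related by a cocycle of germs of biholomorphisms [Ha]. It has a normal bundle $\nu$ and a differential $df:T\mathcal F\to\nu$. It is the pull-back, by a smooth map $f:X\to V$, of a transversely holomorphic foliation of complex codimension $n$ of some manifold $V$.

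A *lift* of $J$ is such a Haefliger structure together with a complex isomorphism $\Phi:(T\mathcal F,J)\to\nu$. The lift is *holonomic* on an open set if $\Phi=df$ there. On that set the $f_j$ are charts, and sliding along their fibres identifies nearby plaques biholomorphically.

Up to homotopy, the lifts of $J$ are the lifts of its classifying map through $B\Gamma_n^{\mathbb C}\to BU(n)$, and they obey the usual obstruction theory [Ha]. The homotopy fibre $F\Gamma$ of this map is $n$-connected ([La], [Ad]; see [Q-T, §1]). In particular it is simply connected. So is the space of linear complex structures on $\mathbb R^{2n}$ inducing a given orientation.

### 1.2. Bands

A *band* is an embedded family of leafwise arcs, parametrized by a transverse interval. Bands have dimension two and $\dim X\geq5$. So finitely many families of leafwise paths can be perturbed into disjoint bands which avoid finitely many given bands and transverse arcs. They can therefore also avoid disjoint sets which an isotopy contracts into small neighbourhoods of such bands and arcs, or of $\partial X$. We refer to this as *general position*.

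### 1.3. Holonomy

**Lemma 1.** *Let $\mathcal F$ be a codimension-one foliation of a closed connected manifold, with no transverse invariant measure. There are finitely many disjoint compact transverse intervals whose interiors together meet every leaf, and such that each of them, say $I$, has arbitrarily many holonomy maps $I\to\operatorname{Int}I$ with disjoint images.*

*Proof.* There is no compact leaf, so a minimal set is either exceptional or the whole manifold. It contains a point $p$ fixed by a holonomy map $h$ with $|h'(p)|<1$. This is Sacksteder's theorem [Sa] in the first case and [D-K-N, Théorème E] in the second.

Take a small interval $I$ around $p$ contracted by $h$. The leaf of $p$ accumulates on $p$, so some holonomy germ $g$ sends $p$ to another point of $\operatorname{Int}I$. For large $j$, the maps $h^j$ and $gh^j$ send $I$ to disjoint subintervals of $\operatorname{Int}I$. Words of a fixed length in these two maps give as many maps as we wish.

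Every leaf accumulates on a minimal set, hence meets such an interval. We conclude by compactness, and make the intervals disjoint by sliding them along the leaves. $\square$

## 2. The lifting Lemma

**Lifting Lemma.** *Every structure on a foliated manifold has a lift.*

Qian and Tang lift rank $n$ bundles over complexes of dimension $2n-1$ [Q-T, Theorem B]. We need two more dimensions. The proof below follows theirs. The changes are the use of Adachi's theorem and a different Step 3.

*Proof.* All cells of $BU(n)$ have even dimension, so it suffices to lift its $2n$-skeleton. If $\mathcal A$ is a local system of spectra on $BU$, then for a space or pair over $BU$ we write $H^a(\,\cdot\,;\mathcal A)$ for $\pi_{-a}$ of the spectrum of sections.

*Step 1: the obstruction.* The fibre $F'$ of $B\Gamma_n^{\mathbb C}\to BU$ is $n$-connected, and $F\Gamma\to F'$ is $2n$-connected. Take, fibrewise, the homotopy fibre of the augmentation from $\Sigma^\infty_+F'$ to the sphere spectrum, and let $\mathcal A$ be its truncation to degrees at most $2n-1$. Its homotopy lies in degrees $[n+1,2n-1]$.

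The connecting map is a cocycle $\delta$, with class in $H^1(BU;\mathcal A)$ [K-W]. A lift to $B\Gamma_n^{\mathbb C}$ gives a null-homotopy of the pull-back of $\delta$. By Freudenthal's theorem, the resulting map from $F\Gamma$ to the space of null-homotopies over a point is $2n$-connected. So it suffices to show that $\delta$ vanishes on $BU(n)$.

Let $\mathcal N=\mathbb T^n\rtimes\mathfrak S_n$ be the normalizer of the maximal torus. Since $\chi(U(n)/\mathcal N)=1$, the transfer [B-G] reduces us to showing that $\delta$ vanishes on $B\mathcal N$.

*Step 2: rational coefficients.* Let $D^m\subset\mathbb T^m$ be the torsion subgroup, with the discrete topology, and put $\mathcal N_0=D^n\rtimes\mathfrak S_n$. Let $(Y,Y_0)$ be $(B\mathbb T^m,BD^m)$ or $(B\mathcal N,B\mathcal N_0)$.

The fibre of $Y_0\to Y$ is a $K(\mathbb Q^m,1)$, so the pair has no cohomology modulo any prime. Hence its spectrum of relative sections of $\mathcal A$ is rational. Let $\mathcal L$ be the system of maps from the rational sphere spectrum to $\mathcal A$. It is rational, with homotopy in degrees $[n,2n-1]$. As $Y_0$ is rationally acyclic, there are natural isomorphisms
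$$H^1(Y,Y_0;\mathcal A)\cong H^1(Y,Y_0;\mathcal L)\cong H^1(Y;\mathcal L).$$
A null-homotopy $s$ of $\delta$ on $Y_0$ thus defines a class $o(s)\in H^1(Y;\mathcal L)$, which vanishes if and only if $s$ extends to $Y$. The linear action of $\mathcal N_0$ on $\mathbb C^n$ gives a null-homotopy $s_0$ on $B\mathcal N_0$. We prove that $o(s_0)=0$.

*Step 3: algebra.* The classifying space of the automorphisms of a fibre of $\mathcal L$ has rational higher homotopy groups, which vanish above degree $n$. So $\mathcal L$ is pulled back from $B'=\prod_{j\leq k}K(\mathbb Q,2j)$, where $k=\lfloor n/2\rfloor<n$.

Put $S=\mathbb Q[c_1,\dots,c_k]$ and $\mathcal M=H^*(B';\mathcal L)$. The module $\mathcal M$ vanishes in degrees below $1-2n$. If $H^*(Y;\mathbb Q)$ has finite type and is free over $S$, induction on the Postnikov tower of $\mathcal L$ gives
$$H^*(Y;\mathcal L)=H^*(Y;\mathbb Q)\otimes_S\mathcal M.$$
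In degree one, only $H^{\leq2n}(Y;\mathbb Q)$ contributes. We draw three consequences.

(a) The class $o(s_0)$ is the pull-back of a class $\omega\in H^1(BU;\mathcal L)$.

(b) A class of $H^1(B\mathbb T^{2n};\mathcal L)$ is determined by its restrictions to the coordinate $n$-tori.

Indeed, let $R_m=\mathbb Q[x_1,\dots,x_m]/(e_1,\dots,e_k)$, where the $e_j$ are the elementary symmetric functions. For $m>k$, the sequence $e_1,\dots,e_k,x_j$ is regular, so $x_j$ is not a zero divisor in $R_m$. For $m>n$, an element of $R_m$ which vanishes modulo each $x_j$ is therefore divisible by $x_1\cdots x_m$. It is zero if its polynomial degree is at most $n$.

By induction, the restriction $R_{2n}\to\bigoplus R_n$ is injective in these degrees. The corresponding map of free $S$-modules is then split injective on the summand generated in these degrees. This proves (b).

(c) There are $2n$ characters $w_1,\dots,w_{2n}$ of $\mathbb T^n$, any $n$ of them independent, such that the map $B\mathbb T^n\to BU$ given by their direct sum is injective on $H^1(\,\cdot\,;\mathcal L)$.

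Indeed, it suffices that $e_1(w),\dots,e_n(w)$ be a regular sequence. Then $H^*(B\mathbb T^n;\mathbb Q)$ is free over $\mathbb Q[c_1,\dots,c_n]$, with a basis containing $1$. This condition is Zariski open and holds for $w=(x_1,\dots,x_n,0,\dots,0)$. So a generic integral $w$ works.

*Step 4: geometry.* Let $U\subset\mathbb C^{2n}$ be the set of points with at least $n$ non-zero coordinates. Its complement has complex codimension $n+1$, so $U$ is $2n$-connected. Through $w$, the group $(\mathbb C^*)^n$ acts locally freely on $U$. Its orbits form a holomorphic foliation of codimension $n$.

This foliation induces Haefliger structures on the Borel constructions of $U$ for the discrete group $D^{2n}$, and for $\mathbb T^n$, which acts along the leaves. Their normal bundles are stably those of the representations $\mathbb C^{2n}$. As $U$ is $2n$-connected, we obtain null-homotopies of $\delta$ on $BD^{2n}$ and on $B\mathbb T^n$. They agree on $BD^n$. Call the first one $s$. Then $w^*o(s)=0$.

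A coordinate subgroup $D^n\subset D^{2n}$ fixes the point whose corresponding coordinates are $0$ and whose other coordinates are $1$. It acts in the standard linear way on a transversal at that point. So $s$ restricts to $s_0$ on this subgroup. By (b), $o(s)$ is the pull-back of $\omega$. By (c), $\omega=0$. $\square$

## 3. Heads and pockets

We now describe the defects. A head is a small region where integrability fails. A pocket is a head together with a neck giving access to it.

### 3.1. Heads

Put $d=2n-1$ and write $\mathbb C^n=\mathbb R^d\times\mathbb R$, with coordinates $(x,y)$. Give $\mathbb R^d$ the standard periodic (Freudenthal) triangulation with vertex set $\mathbb Z^d$. The star $\mathrm{St}$ of the origin is convex and lies in $[-1,1]^d$. Let $\rho$ be the piecewise linear function equal to $1$ at the origin and to $0$ at the other vertices. Put $\theta=1/(2\cdot5^d)$.

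Let $m:\mathbb Z^d\to\mathbb N$ be finitely supported and $1$-Lipschitz for the sup norm. Let $q_m$ be the piecewise linear function with vertex values
$$q_m(w)=-m(w)+\theta\sum_{|v-w|_\infty\leq2}m(v)\ \leq\ 1-\tfrac12m(w).\tag{1}$$
If $m'$ is obtained from $m$ by adding $1$ at the vertex $v$, then
$$(q_{m'}-q_m)(v+x)=\theta\beta(x)-\rho(x),\qquad \beta\geq0,\quad \beta=1\text{ on }[-2,2]^d.\tag{2}$$

On $\mathrm{St}$, the function $q_m(v+x)-q_m(v)$ is the restriction of a positively homogeneous function $\kappa$. Only finitely many $\kappa$ occur. We call them *shapes*.

Choose smooth convex bodies $D$ and $D^+$, with $\mathrm{St}\subset\operatorname{Int}D$ and $D\subset\operatorname{Int}D^+\subset[-2,2]^d$. Take them so close to $\mathrm{St}$ that, for all $m$ and $v$,
$$|q_m(v+x)-q_m(v)-\kappa(x)|<\theta/100\quad\text{on }D^+.$$
Mollifying $\kappa$ gives a smooth $\gamma$ with $|\gamma-\kappa|<\theta/100$ and $|\gamma-x\cdot\nabla\gamma|<\theta/100$. Put
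$$\Sigma=\{x\in D^+,\ |y-\gamma(x)|\leq\theta/4\},\qquad H=\{x\in D,\ |y-\gamma(x)|\leq\theta/8\}.$$
The second inequality on $\gamma$ shows that $\Sigma$ is star-shaped about the origin.

Choose a smooth $\hat\rho\geq\rho$ supported in $\operatorname{Int}D$. Choose a non-decreasing function $\omega$ equal to $0$ below $-\theta/16$ and to $1$ above $\theta/16$. For $\sigma\geq0$ put
$$F_\sigma(x,y)=\bigl(x,\ y-\sigma\hat\rho(x)\,\omega(y-\gamma(x))\bigr).$$
In the matrix $dF_\sigma$, replace the last diagonal entry $a$ by $\mu(a)$, where $\mu$ is a fixed positive function equal to the identity for $a\geq1/2$. Let $J_\sigma$ be the pull-back of $i$ by this matrix.

Then $F_\sigma$ defines a lift of $J_\sigma$. It is holonomic outside a compact subset of $\operatorname{Int}H$, and everywhere if $\sigma$ is small. Also $J_0=i$.

**Definition.** A *head* over a compact interval $T$ is an embedded copy of $\Sigma\times T$ on which $J=J_{\sigma(t)}$. The function $\sigma:T\to[0,1]$ vanishes near $\partial T$ and is called the *intensity*.

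### 3.2. Pockets

Put $r_0=1/100$. All solids below are solids of revolution about the axis, with monotone radius.

Let $E$ lie over $8\leq y\leq9$. Its radius is $r_0$ near $y=9$, less than $2r_0$ for $y>8.25$, and equal to $2r_0$ for $y\leq8.25$. The disc $E\cap\{y=9\}$ is the *mouth*.

For $s\in\{\frac12,1,2\}$, let $\lambda_s$ be the homothety of ratio $s$ sending $8$ to $4$. Let $L_s$ lie over $4\leq y\leq8$, with radius $2r_0$ for $y\geq7$ and $2sr_0$ for $y\leq6.5$. Note that $\lambda_s(E)\subset L_s$.

For each shape, choose $x_0\in\partial D$. Move $\Sigma$, together with $F_\sigma$ and $J_\sigma$, by a complex similarity of large ratio which sends $(x_0,\gamma(x_0))$ to the point $7$. As $D$ is convex, we can arrange the following:

* all the $F_\sigma(H)$ lie in $\{y\leq7\}$;
* the ball of radius $10$ about $7$ lies in $\operatorname{Int}\Sigma$, in the region where $\hat\rho=0$.

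Let $P^0_\emptyset$ be the union of $H$ and of the cylinder of radius $2r_0$ over $6\leq y\leq8$. For a word $w$ in the letters $\frac12,1,2$, define
$$P^0_{sw}=L_s\cup\lambda_s(P^0_w),\qquad P_w=E\cup P^0_w.$$
Each $P_w$ is a ball with corners. We call it a *type*. It is determined by a shape and a word. Near $P_w$ we have a structure $J_\sigma$, equal to $i$ away from the copy of $H$.

**Definition.** A *pocket* of type $P$ and intensity $\sigma$ over $T$ is an embedding $e=(e_t)$ of a neighbourhood of $P\times T$ such that $e_t^*J=J_{\sigma(t)}$.

**Lemma 2.** *The intensity $\sigma$ of a pocket can be replaced by any intensity $\sigma'\geq\sigma$. This is done by a homotopy of $J$ supported arbitrarily near $H\times T$, and creates no non-integrable point outside the pocket.*

*Proof.* In the formula for $F_\sigma$, replace $\sigma$ by $\sigma+(\sigma'-\sigma)\zeta(y-\gamma(x))$, where $\zeta$ decreases from $1$ to $0$ just above $\theta/8$. Where $\zeta'\neq0$, the last diagonal entry of the differential is $1-(\sigma'-\sigma)\hat\rho\,\zeta'\geq1$. Linear interpolation gives the homotopy. $\square$

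## 4. The crumbling Lemma

**Crumbling Lemma.** *Let $J$ have a lift which is holonomic outside a compact set. After a compactly supported homotopy of $J$, and a compactly supported change of the lift, the lift is holonomic outside finitely many disjoint heads. These can be taken of arbitrarily small diameter. On each head the lift is given by $a_t\circ F_{\sigma(t)}$, with $a_t$ complex affine.*

*Proof.* Represent the lift by $f:X\to V$ and $\Phi$. A homotopy of $(f,\Phi)$ through real isomorphisms $\Phi$ induces a homotopy of $J$.

*Step 1: slices.* Choose a generic function $\varphi$ on $X$. Its leafwise critical points form a curve, tangent to $\mathcal F$ only at isolated points. We first make the lift holonomic near this curve. Near the tangencies, replace $f$ by a linear map in local coordinates. Along the remaining transverse arcs, replace $f$ by a map with the same values on the arc and with leafwise differential $\Phi$ there.

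Off the curve, put $\xi=T\mathcal F\cap\ker d\varphi$. The condition that $df:\xi\to\nu$ be injective is open and ample. Indeed, in a principal direction it is empty, or everything, or the complement of a subspace of codimension two. By the relative h-principle for open ample relations [Gr, 2.4], we may assume that $\Phi=df$ on $\xi$.

Call $f$ *positive* where $df$ is an isomorphism with the orientation of $\Phi$. The extensions of $df|_\xi$ to an isomorphism with this orientation form a convex set. So we may deform $f$ through maps which are immersive on $\xi$, and take the lift holonomic near any closed set where $f$ is positive.

*Step 2: flat cells.* Fix $\varkappa\leq1/4$ with $\varkappa\operatorname{diam}D^+<\theta/100$. Let $\eta$ be a leafwise vector field with $d\varphi(\eta)=1$, and write $df(\eta)\equiv v\,\Phi(\eta)$ modulo $\Phi(\xi)$. Choose a compactly supported $\lambda\geq0$ with $v+\lambda>0$.

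Near a given point, choose a transverse holomorphic coordinate of $V$ in which $f=(x,y)$, with $dy=0$ on $\xi$ and $dy(\Phi\eta)>0$ at that point. Then $(x,\varphi,t)$ are coordinates on a small box. On this box $|\nabla_xy|<\varkappa$, and positivity means $\partial y/\partial\varphi>0$.

Write $\lambda=\sum\lambda_j$, with each $\lambda_j\geq0$ supported in such a box. Choose $1$-periodic functions $\omega_j$ with $\omega_j'=1$ outside pairwise disjoint closed intervals $S_j$ of $\mathbb R/\mathbb Z$. Lift $\Phi(\eta)$ to a section $\hat\eta$ of $f^*TV$, and replace $f$ by
$$\exp_f\Bigl(\epsilon\sum_j\lambda_j\,\omega_j(\varphi/\epsilon)\,\hat\eta\Bigr).$$
This changes $df|_\xi$ by $O(\epsilon)$, and replaces $v$ by $v+\sum\lambda_j\omega_j'+O(\epsilon)$. For small $\epsilon$, the new map is positive outside the sets $\operatorname{supp}\lambda_j\cap\{\varphi/\epsilon\in S_j\}$. The new functions $(x,\varphi,t)$ are still coordinates.

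So $f$ is now positive outside finitely many small disjoint cells $Q\times S\times T$, where $Q$ is a cube and $S$, $T$ are intervals. On a cell, $f=(x,y(x,s,t))$. Here $|\nabla_xy|<\varkappa$ everywhere, and $\partial_sy>0$ near the boundary. We are free to replace $y$ by any real function with the same germ along the boundary.

*Step 3: heads.* Let $c_-(x,t)$ and $c_+(x,t)$ be the values of $y$ at the bottom and top of a cell. There is $a>0$ with $c_+-c_-\geq2a$ on $\partial(Q\times T)$. Translate $Q$ and choose $\delta<a/3$ so that $Q$ has its vertices in $\delta\mathbb Z^d$. Put
$$m(v)=\max\bigl(0,\ \delta^{-1}\operatorname{dist}(\delta v,\mathbb R^d\setminus Q)-3\bigr).$$
By (1) and $\varkappa\leq1/4$, we have on $Q\times T$
$$\delta\,q_m(x/\delta)\leq3\delta-\tfrac12\operatorname{dist}(x,\partial Q)<c_+-c_-.\tag{3}$$

Build $m$ from $0$ level by level, adding $1$ successively at vertices $v_1,\dots,v_l$. All the intermediate functions are $1$-Lipschitz. Let $0=q_0,q_1,\dots,q_l=q_m$ be the associated functions, evaluated at $x/\delta$.

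Choose disjoint intervals $S'_1<\dots<S'_l$ in $\operatorname{Int}S$, and intervals $T\Supset T_1\Supset\dots\Supset T_{l+1}$ such that $c_+-c_->a$ for $t\notin T_{l+1}$. Choose an intensity $\sigma_j$ on $T_j$ equal to $1$ on $T_{j+1}$.

Identify the box $\delta(v_j+D^+)\times S'_j\times T_j$ with $\Sigma\times T_j$, preserving the vertical segments and their orientation. Here $\Sigma$ is in the position of 3.1, and its shape is that of $q_{j-1}$ at $v_j$. On this box, prescribe the map
$$\bigl(\delta v_j,\ c_-(\delta v_j,t)+\delta q_{j-1}(v_j)+\delta\theta/2\bigr)+\delta F_{\sigma_j(t)}.$$
Put $Y=(y-c_-)/\delta$. By the choices of $D^+$, $\gamma$ and $\varkappa$,
$$Y>q_{j-1}\ \text{ at the bottom of the box},\qquad Y<q_{j-1}+\theta-\sigma_j\,\rho(x/\delta-v_j)\ \text{ at its top}.$$

We check that these values increase from box to box along each segment $\{x\}\times S\times\{t\}$. Suppose that the segment meets the boxes $j<j'$ consecutively. Then $\sigma_j(t)=1$, so (2) gives $Y<q_j$ on leaving box $j$. The moves between $j$ and $j'$ take place at vertices whose stars miss $x/\delta$. Hence $q_j\leq q_{j'-1}<Y$ on entering box $j'$.

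In the same way, $Y>0$ on entering the first box. On leaving the last one, $Y<q_l$ if $t\in T_{l+1}$, and $Y<2$ otherwise. In both cases $y<c_+$, by (3) or by the choice of $T_{l+1}$. If the segment meets no box, the same inequalities give $c_-<c_+$.

So, locally in $(x,t)$, the function $y$ extends with $\partial_sy>0$ outside the boxes. A partition of unity in $(x,t)$ gives a global extension. The boxes are the required heads. $\square$

## 5. The neck Lemma

We now join a head to a given chart by a standard neck. The chart need not continue analytically up to the head, so we must perturb it. The perturbation will be holomorphic and decaying on a large set.

Put
$$\Omega=\{y\geq0,\ |z'|\leq1\},\qquad\Omega'=\{y\geq1,\ |z'|\leq3/4\},\qquad\Xi(z)=(e^{-z_1},z').$$
Let $K_1$ be the product of the closed unit disc and the closed unit ball. Then $\Xi$ maps $\Omega$ onto $K_1\setminus Z$, where $Z$ is the first coordinate hyperplane.

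**Definition.** A family $g_t:\Omega\to\mathbb C^n$ is *$\epsilon$-small* if $g_t(z)=z+e^{-z_1}p_t(\Xi(z))$, where $p_t$ is smooth in $t$, holomorphic near $K_1$, and bounded by $\epsilon$ on $K_1$.

All derivatives of $g_t-\mathrm{id}$ with respect to $(z,t)$ are then $O(e^{-y})$.

Let $w_\ell$ be the word made of $\ell$ letters $\frac12$, then $2^\ell+3$ letters $1$, then $\ell$ letters $2$. Adding up the lengths, one finds that $P_{w_\ell}$ ends with the translate of $P^0_\emptyset$ by $-16$. In this Section we translate $\Sigma$ and $H$ accordingly.

Let $\Gamma_1$ be the cone of radius $y/100$ over $[0,9]$. Let $\Gamma_2$ be the union of the cone of radius $|y+4|/100$ over $[-8,-4]$ and of the translated $P^0_\emptyset$. Note that $\Gamma_2\subset\operatorname{Int}\Sigma$. The shrinking part of $P_{w_\ell}$ lies in $\Gamma_1$, its growing part lies in $\Gamma_2$, and its middle part has radius $2^{1-\ell}r_0$. Therefore
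$$\text{every neighbourhood of }\ \Gamma_1\cup[-4,0]\cup\Gamma_2\ \text{ contains }P_{w_\ell}\text{ for large }\ell.\tag{4}$$

Let $K_2\subset\{y\leq-4\}$ be a closed ball centred on the axis and passing through $-4$. Take it so large that its interior contains $\Gamma_2\setminus\{-4\}$ and the sets $F_\sigma(H)$, $0\leq\sigma\leq1$.

**Definition.** Let $J$ have a lift. A *route* over $T$ consists of the following data.

(i) An embedding $\alpha$ of a neighbourhood of $\Gamma_1\times T$, whose inverse is a chart of the lift.

(ii) A disjoint embedding $b$ of a neighbourhood of $\Gamma_2\times T$, with $b_t^*J=J_{\sigma(t)}$.

(iii) A band in the holonomic set from $\alpha(0)$ to $b(-4)$, otherwise disjoint from $\alpha(\Gamma_1)$ and $b(\Gamma_2)$.

We require one of two conditions, locally in $t$. Either $b_t$ is affine near $-4$ in a chart of the lift, or $b_t$ extends to a holomorphic embedding of a neighbourhood of $K_2$ into the holonomic set.

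**Neck Lemma.** *Given a route and $\epsilon>0$, there is a homotopy of $J$, supported near $b(H\times T)$ and stationary where $\sigma=0$, after which the following holds. Arbitrarily close to the route there is a pocket $e$ of intensity $\sigma$, which contains all non-integrable points near the route. Near its mouth, $e_t=\alpha_t\circ g_t$, where $g$ is $\epsilon$-small. If the route is independent of $t$ near the initial point of $T$, so is $e$.*

*Proof.* Bend the arcs near their ends so that they follow the axis in the coordinates $\alpha$ and $b$. Let $Y_t$ be the complex manifold obtained by gluing neighbourhoods of $K_1$ and $K_2$ to a thin neighbourhood of the arc. The gluings are made only near the two endpoints, by $\Xi\circ\alpha_t^{-1}$ and $b_t^{-1}$. Let $S_t\subset Y_t$ be the union of $K_1$, $K_2$ and the arc. Define $S\subset Y$ in the same way from the segment $[-4,0]\subset\mathbb C^n$. The map $\Xi$ extends to a local biholomorphism $Y\to\mathbb C^n$.

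The family $Y_t$ is locally trivial near $S_t$. Indeed, the identification of nearby plaques in 1.1 is the identity in the coordinates of $K_1$. It extends over $K_2$ by the last requirement on a route.

Choose a smooth family of embeddings $j_t$ of a neighbourhood of $S$ into $Y_t$ such that $j_t(S)=S_t$, $j_t$ is the identity near $K_1\cup K_2$, and $dj_t$ is complex linear along the segment. This is possible because the complex frames with given first vector form a connected space.

We use the following theorem of Forstnerič [Fo, Theorems 3.1 and 3.2]. Let $K\cup R$ be compact in a complex manifold, with $R$ a smooth totally real submanifold. Assume that $K$, and some compact neighbourhood of $K$ in $K\cup R$, are holomorphically convex. Let a map be holomorphic near $K$ and smooth on $R$. Then it is approximated, uniformly on $K$ and in the $C^1$ sense on $R$, by maps holomorphic near $K\cup R$. These may be chosen to agree with it to any finite order along a subvariety missing $R$.

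We take for $K$ a slight enlargement of $K_1\cup K_2$. We take for $R$ the part outside $K$ of the image by $j_t$ of a thin neighbourhood of the segment in $\mathbb R^n$. The hypothesis holds, because the union of a compact convex set invariant under conjugation and of a compact subset of $\mathbb R^n$ is polynomially convex [S-C]. Since $R$ has dimension $n$, the approximation controls the whole complex differential along the arc.

We obtain the following statement. Consider a smooth family of maps to $\mathbb C^n$, defined near $S_t$, holomorphic near $K_1\cup K_2$, with complex linear differential along the arc, and equal to $\Xi$ to second order along $Z$. Then it is approximated to first order along $S_t$ by a smooth family of holomorphic maps satisfying the same condition on $Z$. For the dependence on $t$, note that an approximant at $t_0$ also serves for nearby $t$, by local triviality. One then uses a partition of unity in $t$.

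Apply this first to $\Xi\circ j_t^{-1}$. We get local biholomorphisms $\psi_t$ defined near $S_t$. Apply it next on $Y$, to $\psi_t\circ j_t$, with a much higher precision, and compose with the local inverse of $\psi_t$. We get holomorphic embeddings $e_t$ of a fixed neighbourhood of $S$ into $Y_t$. They are arbitrarily close to $j_t$ to first order along $S$, and equal the identity to second order along $Z$. By the Schwarz Lemma, $e_t|_{K_1}$ lifts through $\Xi$ to an $\epsilon$-small family $g_t$.

By (4), $e_t$ is defined on $P_{w_\ell}$ for large $\ell$. The image is close to the route, so we may regard it as lying in the leaf. Where $\sigma=0$ it is a pocket.

In general we correct $e_t$ near $H$. In the coordinates $b_t$, it is holomorphic and close to the identity on $K_2\supset F_\sigma(H)$. The equation
$$F_\sigma\circ e'_t=e_t\circ F_\sigma$$
has a unique solution close to the identity near $\partial H$, and on all of $H$ when $\sigma$ is small. This solution equals $e_t$ when $\sigma=0$ and near the lateral boundary of $H$. Extend it over $H$ by interpolating with $e_t$, using a cut-off function of the point and of $\sigma$.

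On $e'_t(H)$, replace $J$ by the image of $J_\sigma$. The two structures are uniformly close. They agree near the boundary and for small $\sigma$. So this replacement is achieved by a homotopy of the required kind, and $e'$ is the required pocket. $\square$

## 6. Exchanging pockets

Put
$$\Pi=\{9\leq y\leq30,\ |\operatorname{Im}z_1|\leq(y-8)/4,\ |z'|\leq1/2\},$$
and let $\Pi_-$ be its face $y=9$. Every type is attached to $\Pi$ along its mouth. An *outlet* is a map
$$\alpha(z)=(2z_1+12,\ c+bz'),\qquad b>0,\quad|c|+b<1/2.$$
It sends $\Pi_-$ into the face $y=30$. Its *column* is the set
$$\{11\leq y\leq30,\ |\operatorname{Im}z_1|\leq2/3,\ |z'-c|\leq b\}\subset\Pi,$$
which contains $\alpha(\Gamma_1)$. Fix an outlet $\alpha_0$, and a column $C$ disjoint from that of $\alpha_0$.

The next Lemma removes one letter from a neck. Its cost does not depend on the rest of the pocket. Put $G_s=\Pi\cup E\cup L_s$. Choose an embedding $\iota$ of a neighbourhood of $E$ which equals $\alpha_0$ near the mouth, equals $\lambda_s$ for $y\leq8.5$, and sends the rest of $E$ into $\operatorname{Int}G_s\setminus C$.

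**Lemma 3.** *There is a structure on $G_s\times[0,3]$ with the following properties.*

*(i) It equals $i$ near the boundary and near $C\times[0,3]$, and is homotopic to $i$ relative to these sets.*

*(ii) It equals $\iota_*i$ near $\iota(E)\times[1,2]$.*

*(iii) It has a lift which is holonomic near all these sets, with charts the identity and $\iota^{-1}$.*

*Proof.* Let
$$A=\bigl((\partial G_s\cup C)\times[0,1]\bigr)\cup\bigl(G_s\times\{0\}\bigr)\cup\bigl(\iota(E)\times\{1\}\bigr).$$
The identity and $\iota^{-1}$ differ by $\alpha_0$ or $\lambda_s$ where the pieces meet. So they define a structure with a holonomic lift near $A$.

The set $A$ has the homotopy type of a circle. Hence $(G_s\times[0,1],A)$ has cohomology only in degree two. Both fibres in 1.1 are simply connected, so first the structure and then its lift extend to $G_s\times[0,1]$.

Pull them back by a function $[0,3]\to[0,1]$ equal to $0$ near the ends and to $1$ near $[1,2]$. Scaling this function down to $0$ gives the homotopy in (i). $\square$

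Now let $I$ be a compact interval. Let $I_a\subset\operatorname{Int}I$ be finitely many disjoint compact intervals, with arbitrary types $P_a$ and intensities $\sigma_a$. Choose intervals $I'_a\subset\operatorname{Int}I_a$ whose interiors contain $\operatorname{supp}\sigma_a$. Let $\chi$ be an intensity on $I$ equal to $1$ on all the $I_a$. Put
$$\mathcal G=(\Pi\times I)\cup\bigcup_a(P_a\times I_a).$$
Near $\mathcal G$, let $J^0$ be the structure equal to $i$ on $\Pi\times I$ and to $J_{\sigma_a(t)}$ on $P_a\times I_a$.

**Proposition 1.** *There are outlets $\alpha_1,\dots,\alpha_N$, depending only on $n$, with disjoint columns in $C$. For each $\epsilon>0$ there are types $P^1,\dots,P^N$, independent of the data above, with the following property.*

*The structure $J^0$ is homotopic, with support in $\operatorname{Int}\mathcal G$, to a structure $J'$ which is integrable outside the following disjoint pockets.*

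*(i) For $1\leq k\leq N$, a pocket of type $P^k$ and intensity $\chi$ over $I$. Near its mouth it equals $\alpha_k\circ g_{k,t}$, where $g_k$ is $\epsilon$-small and constant near $\partial I$. Elsewhere it lies in $\operatorname{Int}\mathcal G$.*

*(ii) For each $a$ such that $P_a$ has a non-empty word $sw$, a pocket in $\mathcal G$ over $I'_a$, with the same shape, with word $w$ and with intensity $\sigma_a$. Near its mouth it equals $\alpha_0$.*

*Moreover, $J'=i$ on the part $y\geq20$ of the columns of $\alpha_1,\dots,\alpha_N$.*

*Proof.* *Step 1: models.* We consider finitely many model families, with parameter $\tau\in[0,3]$. Three of them are given by Lemma 3. For each shape there is one more, namely $J_{\bar\sigma(\tau)}$ on $\Pi\cup P_\emptyset$, where $\bar\sigma(\tau)=\tau$ on $[0,1]$ and $\bar\sigma=0$ near $3$.

Apply the Crumbling Lemma in the interior of each model, away from $C$ and, in the first three, from $\iota(E)\times[1,2]$. Let $N$ be the total number of heads. Number them, and choose $\alpha_1,\dots,\alpha_N$ with disjoint columns in $C$.

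*Step 2: routes.* Let head $k$ lie over $T_k$. By general position, join it to $\alpha_k(0)$ by a band over $T_k$. The band avoids the other heads and bands of the same model, the other columns, the part $y>12$ of its own column, and $\iota(E)\times[1,2]$. Inside $\Sigma$, it leaves the vertex of $\Gamma_2$ along the ray issued from the centre of $\Sigma$. This is a route over $T_k$.

We extend it to $[0,3]$. Near both ends of $T_k$ the intensity vanishes, so $\Sigma$ carries the standard structure there. As $\tau$ moves towards an end, first shrink $\Gamma_2$ by homotheties towards the centre of $\Sigma$, prolonging the arc along the ray. This is possible because $\Sigma$ is star-shaped. When the ratio is small, the whole of $K_2$ is embedded. Then slide this small ball back along the arc, through holomorphic embeddings, to a fixed position in the part $y<12$ of column $k$. Keep it there outside $T_k$.

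The Neck Lemma now gives a pocket $e_{k,\tau}$ over $[0,3]$, of some type $P^k$. For $\tau$ near $0$ it is a constant holomorphic embedding $e_{k,0}$, which lies in column $k$ except near its mouth.

*Step 3: the general case.* If $P_a$ has the empty word, use on $(\Pi\cup P_a)\times I_a$ the model of its shape, with $\tau=\sigma_a(t)$.

If its word is $sw$, then $\Pi\cup P_a=G_s\cup\lambda_s(P^0_w)$. Keep $J^0$ on the second piece. On $G_s$ use the model of the letter $s$, with a function $\tau(t)$ equal to $0$ near $\partial I_a$ and to $3/2$ on $I'_a$. The maps $\iota$ and $\lambda_s$ together embed $P_w$, and this is the pocket in (ii).

For $t$ outside the $I_a$, keep $i$. Define pocket $k$ to be $e_{k,\tau(t)}$ when its model is in use, and $e_{k,0}$ for all other $t\in I$. Its intensity is at most $\chi$. Raise it to $\chi$ by Lemma 2. $\square$

## 7. Foliations without invariant measure admit integrable almost CR-structures

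**Theorem A.** *Let $\mathcal F$ be a smooth codimension-one foliation of a closed manifold $M$, with no transverse invariant measure. Then every almost complex structure on $T\mathcal F$ is homotopic to a smooth integrable one.*

*Proof.* For $n=1$ there is nothing to prove, so let $n\geq2$. We may assume that $M$ is connected. Let $J$ be the given structure. We write the proof for one interval $I$ in Lemma 1. If there are several, the same construction is made disjointly for each of them.

*Step 1: the set $W$.* Choose holonomy maps $h_0,\dots,h_N,h_*:I\to\operatorname{Int}I$ with disjoint images. Let $W$ be the quotient of $\Pi\times I$ by
$$(\alpha_k(z),t)\sim(z,h_k(t)),\qquad z\in\Pi_-,\quad 0\leq k\leq N.$$
It is a thickening of a transverse interval with $N+1$ bands attached. Its leaves are thickened trees, as in Hirsch's example [Hi]. Let $W^*$ be $W$ with $\Gamma_1\times h_*(I)$ attached.

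Choose leafwise paths realizing the $h_k$ and put them in general position. Thickening them embeds a neighbourhood of $W^*$ in $M$, preserving the orientation of the leaves. The coordinates $z$ differ by the maps $\alpha_k$, so they define near $W^*$ a structure $i$ with a holonomic lift.

The set $W^*$ has the homotopy type of a graph. By 1.1 we may deform $J$ so that $J=i$ near $W^*$. By 1.1 and the Lifting Lemma, the holonomic lift extends to a lift of $J$ on $M$.

*Step 2: the initial pockets.* Apply the Crumbling Lemma to $M\setminus W^*$. The heads are small, so holonomy carries the interval of each of them into $I$. Compose with $h_*h_0^jh_1$, using a different $j$ for each head. These intervals then land in disjoint subintervals of $h_*(I)$.

By general position, we obtain disjoint routes from the heads to $\Gamma_1\times h_*(I)$. Let $\epsilon>0$. It will be taken small in terms of the choices made so far. Apply the Neck Lemma, and shorten the intervals slightly.

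Now $J$ equals $i$ on a neighbourhood of $W^*$ independent of $\epsilon$. It is integrable outside finitely many *initial pockets*, which lie over disjoint intervals $R_j\subset h_*(I)$. Near their mouths they are given by $\epsilon$-small maps $g_{*,t}$, defined for $t$ near $\bigcup R_j$.

*Step 3: closing the exchange.* Let $\chi$ be an intensity on $I$ equal to $1$ on the images of $h_0,\dots,h_N,h_*$. We form a list of triples $(I_a,P_a,\sigma_a)$. It starts with:

* the intervals $R_j$, with the types and intensities of the initial pockets;
* the triples $(h_k(I),\ P^k,\ \chi\circ h_k^{-1})$, for $1\leq k\leq N$.

Whenever a triple of the list has a non-empty word, we choose $I'_a$ and add a new triple. Its interval is $h_0(I'_a)$, its intensity is $\sigma_a\circ h_0^{-1}$, and its type is $P_a$ with the first letter removed.

The list is finite. Its intervals are disjoint, since they lie in distinct sets $h_0^r(R_j)$ or $h_0^rh_k(I)$. Apply Proposition 1 to this list. We obtain a structure $J'$ on $\mathcal G$.

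Through the maps $h_k$, the members of the list correspond bijectively to the pockets of $J'$ together with the initial pockets. This correspondence preserves types and intensities. We call the pocket corresponding to $a$ the *parent* of $a$. We want to replace each parent by the restriction of $J'$ to $P_a\times I_a$. For this we must first absorb the errors $g$.

*Step 4: the errors.* Put $g_{0,t}=\mathrm{id}$, and extend the $g_k$ as constants beyond $I$. We look for holomorphic maps $G_t=\mathrm{id}+u_t$ on $\Omega'$, smooth in $t$, such that
$$\alpha_k\circ G_{h_k(t)}=G_t\circ\alpha_k\circ g_{k,t}\quad(t\text{ near }I),\qquad G_t=g_{*,t}\quad(t\text{ near }R_j).\tag{5}$$

Choose cut-off functions $\chi_k$ equal to $1$ near $h_k(I)$, and $\chi_*$ equal to $1$ near $\bigcup R_j$, with disjoint supports in $\operatorname{Int}I$. Write $t_k=h_k^{-1}(t)$, and put
$$v_t=\chi_*(t)(g_{*,t}-\mathrm{id})+\sum_k\chi_k(t)(g_{k,t_k}-\mathrm{id}),$$
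$$(\mathcal Tu)_t=\sum_k\chi_k(t)\,(d\alpha_k)^{-1}\,u_{t_k}\circ\alpha_k\circ g_{k,t_k}.$$
The $\alpha_k$ are affine, so (5) follows from the linear equation $u=v+\mathcal Tu$. We show that $u=\sum_{r\geq0}\mathcal T^rv$ converges in $C^\infty$.

The supports of the $\chi_k$ are disjoint. So $\mathcal T^rv$ is locally a single product. Its factors are $r$ cut-off functions, $r$ matrices, and the composition of $v$ with $r$ maps of the form
$$(z,t)\longmapsto\bigl(\alpha_k(g_{k,t_k}(z)),\ t_k\bigr).$$
Each of these maps sends $\Omega'$ into itself, has bounded derivatives of every positive order, and replaces $y$ by at least $2y+1$. The derivatives of order at most $p$ of an $r$-fold composition grow at most exponentially in $r$. On the other hand, the derivatives of $v$ are $O(e^{-y})$, and they are evaluated where $y\geq2^r$. Hence
$$\|\mathcal T^rv\|_{C^p}\leq C_p^{\,r+1}\exp(-2^r),$$
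and the series converges in every $C^p$. For $p=0$ the same computation gives $|u|\leq C\epsilon$, with $C$ depending only on the outlets. By the Cauchy estimates, $G_t$ is $C^1$-close to the identity near $\Pi$.

Using fixed cut-off functions, choose diffeomorphisms $\Psi_t$, $C^1$-close to the identity, which equal $\alpha_kg_{k,t}\alpha_k^{-1}$ near $\alpha_k(\Pi_-)$. We take them equal to the identity outside small neighbourhoods of the faces $\alpha_k(\Pi_-)$, $k\geq1$. On these neighbourhoods $J'=i$.

By (5), the maps $G_t\circ\Psi_t$ are compatible with the identifications defining $W$. They define a leafwise map on a fixed neighbourhood of $W$, which is $C^1$-close to the identity along the leaves. For small $\epsilon$, a cut-off extends it to a diffeomorphism $\Theta$ of $M$, isotopic to the identity. Put
$$J_{\rm out}=\Theta^*J\ \text{ on }M,\qquad J_{\rm in}=\Psi^*J'\ \text{ on }\mathcal G.$$
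Since $G_t$ is holomorphic,
$$J_{\rm out}=\Psi^*i\quad\text{near }W.\tag{6}$$
Near their mouths, the pockets of $J_{\rm in}$ are now given exactly by the $\alpha_k$. Those of $J_{\rm out}$ are given exactly by the identity.

*Step 5: gluing.* Shorten each $I_a$ slightly, so that its parent is defined over a neighbourhood of it. This is harmless, since $J'=J^0$ and $\sigma_a=0$ near the ends of $P_a\times I_a$.

Thicken each $P_a$ slightly inside $\{y\leq9\}$, and enlarge $\mathcal G$ accordingly. We do this for longer words first. We can then arrange that the thickened parents are disjoint and lie, apart from their mouths, in $\operatorname{Int}\mathcal G$ or in $M\setminus W$.

Choose an isotopy, fixed near the mouth, which compresses $P_a$ onto a thin collar $B_a$ of the mouth. We use it twice. First, it identifies $P_a$ with $B_a$, so that
$$\mathcal G=(\Pi\times I)\cup\bigcup_a(B_a\times I_a).$$
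Second, it compresses the parent of $a$ onto $\alpha_k(B_a)$, or onto $B_a$ in the case of an initial pocket. Extend these last isotopies to ambient ones, supported in $\operatorname{Int}\mathcal G$ or in $M\setminus W$, and transport $J_{\rm in}$ and $J_{\rm out}$ by them.

The map $\Pi\times I\to W\subset M$ now extends to $\mathcal G$, and it sends $B_a\times I_a$ onto the parent of $a$. Define a structure $\hat J$ on $M$ as follows:

* on the parent of $a$, it is the restriction of $J_{\rm in}$ to $B_a\times I_a$;
* on the rest of $W$, it is the restriction of $J_{\rm in}$ to $\Pi\times I$;
* elsewhere it is $J_{\rm out}$.

These definitions match. Along the boundary of a parent, away from its mouth, both sides carry the model structure $J_{\sigma_a}$. Across the mouth of $B_a$, the structure is $J_{\rm in}$ on both sides. Along the rest of $\partial(\Pi\times I)$, both sides carry $\Psi^*i$, by (6). So $\hat J$ is smooth.

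The structures $J_{\rm in}$ and $J_{\rm out}$ are integrable outside the parents, and no part of a parent has been kept. So $\hat J$ is integrable.

*Step 6: the homotopy class.* The structure $J_{\rm in}$ is homotopic to $\Psi^*J^0$ relative to $\partial\mathcal G$. The ball $B_a\times I_a$ retracts by deformation onto its intersection with $\partial\mathcal G$. So the structures on it with the given germ along that intersection form a contractible space.

We may therefore perform the homotopy in two stages. The first is supported near the sets $B_a\times I_a$ and restores the structures $J_{\sigma_a}$ on them. The second is supported in $\operatorname{Int}(\Pi\times I)$.

In $\mathcal G$, the support of the first stage is disjoint from the parents, so this stage induces a homotopy of $\hat J$. At its end every parent has recovered its own structure. The second stage is then a homotopy on $W$, relative to the boundary, and by (6) it ends at $J_{\rm out}$. Finally, $J_{\rm out}$ is homotopic to $J$. $\square$

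**Remark.** The factor $2$ in the first coordinate of the outlets is what gives smoothness in Step 4. With a translation, the errors would decay only exponentially. This would not compensate the growth of all transverse derivatives under the expanding maps $h_k^{-1}$.

## 8. Foliations of simply connected manifolds

**Theorem B.** *Let $\mathcal F$ be a smooth codimension-one foliation without compact leaf of a closed simply connected manifold $M$.*

*(i) Every almost complex structure on $T\mathcal F$ is homotopic to a smooth integrable one.*

*(ii) If $M=\mathbb S^5$, then $\mathcal F$ is the underlying foliation of a foliation by complex surfaces.*

*Proof.* Suppose that there is a transverse invariant measure. It has no atom, since there is no compact leaf. Its support contains no exceptional minimal set, because Sacksteder's contraction would then force an atom. So $\mathcal F$ is minimal and the measure has full support.

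As $M$ is simply connected, integrating the measure along paths gives a continuous function on $M$. It is strictly monotone on transversals, hence has no maximum. This is impossible, and (i) follows from Theorem A.

For (ii), we need an almost complex structure on $T\mathcal F$; compare [M-V2, Section 5]. Oriented rank four bundles over $\mathbb S^5$ are classified by $\pi_4(SU(2)\times SU(2))=\mathbb Z_2\oplus\mathbb Z_2$. The map to $\pi_4(SO(5))=\mathbb Z_2$ is the sum. Since $T\mathbb S^5$ is not trivial, $T\mathcal F$ has class $(1,0)$ or $(0,1)$. Its structure group thus reduces to $SU(2)$. $\square$

Meigniez proved that every co-oriented hyperplane field on a closed manifold of dimension at least four is homotopic to a smooth foliation with all leaves dense [Me, Theorem A]. We deduce the following.

**Corollary.** *On a closed simply connected manifold of dimension at least five, every codimension-one almost CR-structure is homotopic to a foliation by complex manifolds with all leaves dense. This applies to the standard structure of $\mathbb S^{2n+1}$ for every $n\geq2$.*

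## 9. Concluding remarks

Theorem A locates any obstruction to integrability in codimension one: it can occur only in the presence of a transverse invariant measure. The compact leaf used in [M-V2] is the simplest such measure. We do not know which foliations with an invariant measure carry an integrable structure. For $n\geq3$ this question contains Yau's problem.

We have also not determined the set of integrable structures up to equivalence. In Step 4 one can add to $v$ any sufficiently small family of the same form, supported in a gap between the intervals $h_k(I)$ and away from the $R_j$. This suggests that the set is infinite-dimensional for every foliation in Theorem A with $n\geq2$, unlike the example of [M-V2]. We have not proved that the resulting structures are inequivalent.

## References

[Ad] M. Adachi, *A note on complex structures on open manifolds*, J. Math. Kyoto Univ. 17 (1977); *Construction of complex structures on open manifolds*, Proc. Japan Acad. 55 (1979).

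[B-G] J. Becker, D. Gottlieb, *The transfer map and fiber bundles*, Topology 14 (1975).

[Be] M. Bertelson, *A h-principle for open relations invariant under foliated isotopies*, J. Symplectic Geom. 1 (2002).

[B-M] M. Bertelson, G. Meigniez, *Conformal symplectic structures, foliations and contact structures*, arXiv:2107.08839.

[B-W] J. Block, S. Weinberger, *Aperiodic tilings, positive scalar curvature, and amenability of spaces*, J. Amer. Math. Soc. 5 (1992).

[B-E-M] M. S. Borman, Y. Eliashberg, E. Murphy, *Existence and classification of overtwisted contact structures in all dimensions*, Acta Math. 215 (2015).

[C-P-P] R. Casals, Á. del Pino, F. Presas, *H-principle for 4-dimensional contact foliations*, arXiv:1406.7238.

[D-K-N] B. Deroin, V. Kleptsyn, A. Navas, *Sur la dynamique unidimensionnelle en régularité intermédiaire*, Acta Math. 199 (2007).

[E-M] Y. Eliashberg, N. Mishachev, *Wrinkling of smooth mappings and its applications I*, Invent. Math. 130 (1997).

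[Fo] F. Forstnerič, *Holomorphic submersions from Stein manifolds*, Ann. Inst. Fourier 54 (2004).

[Gr] M. Gromov, *Partial differential relations*, Springer, 1986.

[Ha] A. Haefliger, *Homotopy and integrability*, Lecture Notes in Math. 197 (1971).

[Hi] M. Hirsch, *A stable analytic foliation with only exceptional minimal sets*, Lecture Notes in Math. 468 (1975).

[K-W] J. Klein, B. Williams, *Homotopical intersection theory I*, Geom. Topol. 11 (2007).

[La] P. Landweber, *Complex structures on open manifolds*, Topology 13 (1974).

[M-V1] L. Meersseman, A. Verjovsky, *A smooth foliation of the 5-sphere by complex surfaces*, Ann. of Math. 156 (2002).

[M-V2] L. Meersseman, A. Verjovsky, *On the moduli space of certain smooth codimension-one foliations of the 5-sphere by complex surfaces*, arXiv:math/0411381.

[M-V3] L. Meersseman, A. Verjovsky, *Corrigendum to "A smooth foliation of the 5-sphere by complex surfaces"*, Ann. of Math. 174 (2011).

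[Me] G. Meigniez, *Regularization and minimization of Haefliger structures of codimension one*, arXiv:0904.2912.

[Q-T] C. Qian, Z. Tang, *The Gromov–Landweber–Adachi problem concerning complex structures on open manifolds*, arXiv:2612.37064.

[Sa] R. Sacksteder, *Foliations and pseudogroups*, Amer. J. Math. 87 (1965).

[S-C] M. Smirnov, E. Chirka, *Polynomial convexity of some sets in $\mathbb C^n$*, Mat. Zametki 50 (1991).
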